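\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Conjecture II and Zero Cycles in Type $E_6$]{Serre's Conjecture II and Zero Cycles of Degree One on Principal Homogeneous Spaces of Type $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{MSC 2020 Primary Classification: 11E72\\ MSC 2020 Secondary Classification: 20G41, 16K20}


\begin{abstract}
Let $k$ be a perfect field of cohomological dimension $\leq 2$. Let $G$ be a simply connected $k$-group of type $E_6$ whose Tits algebra is not a division algebra. We show that every principal homogeneous space under $G$ has a zero cycle of degree one. Equivalently, Serre's Conjecture II holds for these groups over every field whose absolute Galois group is a pro-$p$ group. This was known for Tits algebras of index $1$ or $3$. The new case is index $9$, in which $G$ is anisotropic.
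\end{abstract}

\maketitle

\section*{Introduction}

Serre's Conjecture II \cite[III.3.1]{SerreGC} predicts that a principal homogeneous space under a simply connected semisimple group over a perfect field of cohomological dimension $\leq 2$ has a rational point. Even the following weaker statement is not known in general.

\bigskip

\begin{description}
\item[Z] Over a perfect field of cohomological dimension $\leq 2$, every principal homogeneous space under a simply connected semisimple group has a zero cycle of degree one.
\end{description}

\bigskip

What separates {\bf Z} from Conjecture II is another question of Serre, namely whether a principal homogeneous space with a zero cycle of degree one has a rational point. Black \cite{Black} answered that question positively in virtual cohomological dimension $\leq 2$, assuming the Hasse principle for the associated simply connected group. For a field without orderings, her assumption is Conjecture II itself.

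Bayer and Parimala \cite{BP95} proved Conjecture II for the classical groups and for types $G_2$ and $F_4$. Statement {\bf Z} is the first case of a conjecture of Izquierdo and Lucchini Arteche on fields of arbitrary cohomological dimension, and it is known for all groups without factors of type $E_6$ or $E_7$ \cite{ILA}. In these two types the results depend on the index of the Tits algebra. By work of Gille \cite{Gille01} and Chernousov \cite{Chernousov}, Conjecture II holds in type $E_7$ if the index is at most $4$, and in type $E_6$ if it is at most $3$ (see \cite{GilleSurvey}, \cite{GilleBook}).

In type $E_6$ the Tits algebra has degree $27$. Its index can be $9$ or $27$ even in cohomological dimension $2$, because Merkurjev's construction of such fields preserves indices. The group is then anisotropic \cite{Tits}. As far as we know, neither Conjecture II nor {\bf Z} has been established for either index. We prove {\bf Z} for index $9$.

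\begin{theorem}\label{intro}
Let $k$ be a perfect field of cohomological dimension $\leq 2$. Let $G$ be a simply connected $k$-group of inner or outer type $E_6$ and let $X$ be a principal homogeneous space under $G$. If the Tits algebra of $G$ is not a division algebra, then $X$ has a zero cycle of degree one. In all cases $X$ has a zero cycle of degree three.
\end{theorem}

The theorem implies the corresponding case of the conjecture of Izquierdo and Lucchini Arteche in characteristic zero (Corollary \ref{higher}). It also gives a Hasse principle for zero cycles, and with it a converse to Black's theorem.

\begin{corollary}\label{introcor}
Let $k$ be a perfect field of virtual cohomological dimension $\leq 2$. Let $G$ be a simply connected $k$-group of inner type $E_6$ whose Tits algebra is not a division algebra. A principal homogeneous space under $G$ has a zero cycle of degree one if and only if it has a point over every real closure of $k$. Hence the Hasse principle holds for this class of groups if and only if Serre's question has a positive answer for it.
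\end{corollary}

These results fall short of Conjecture II in type $E_6$ in two ways. We obtain rational points only when the absolute Galois group is a pro-$p$ group, and we do not prove {\bf Z} for index $27$.

The proofs for index $\leq 3$ rest on the isotropy of $G$. For index $9$ we describe $G$ by three algebras of degree $3$, using a subgroup of type $A_2\times A_2\times A_2$. The difficulty is that many triples give the same Tits algebra, and no larger proper connected subgroup is available in which to compare them. We compare them along rational curves. Certain lines in an algebra of degree $3$ carry families of torsors which ramify only at one cubic point. We remove this ramification by a base change, which we find as a conic on a cubic hypersurface defined by a reduced norm.

Some of the tools are borrowed. Building a subgroup from the conjugates of a parabolic subgroup goes back to Harder \cite{Harder66} and is used in \cite{Gille01} and \cite{Chernousov}. Using reduced norms to remove the ramification of a torsor on the line is Gille's method for the norm principle \cite{Gille97}. The grading in Lemma \ref{cube} was studied by Vinberg \cite{Vinberg}, and Lemma \ref{flex} amounts to choosing a triangle of flexes on one of the plane cubics of \cite{BhargavaHo}. Products of two Kummer elements were considered by Haile \cite{Haile}.

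\section{Algebraic Groups}

Here we fix a model of the split group of type $E_6$ and prove two geometric lemmas. The field $k$ has characteristic zero and contains a primitive cube root of unity $\omega$.

Let $G^d$ be the split simply connected group of type $E_6$. Let $Z$ be its center, $\bar G^d=G^d/Z$, and $\mathfrak g$ the Lie algebra. The extended Dynkin diagram gives a subgroup $H\subset G^d$ of type $A_2\times A_2\times A_2$ and a decomposition
\[
\mathfrak g=\mathfrak{sl}(V_1)\oplus\mathfrak{sl}(V_2)\oplus\mathfrak{sl}(V_3)\oplus V\oplus V^*,\qquad V=V_1\otimes V_2\otimes V_3,
\]
where each $V_i$ has dimension $3$. Let $\bar H=H/Z$ and let $\nu$ be the kernel of the product map $\mu_3^3\to\mu_3$. Then $H$ is the quotient of $SL_3^3$ by the diagonal $\mu_3$, and $\bar H=SL_3^3/\nu$. We identify $Z=\nu/\mu_3$ with $\mu_3$ by $(\lambda_1,\lambda_2,\lambda_3)\mapsto\lambda_1/\lambda_2$. It is convenient to write
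\begin{equation}\label{Hbar}
\bar H=\frac{\{(g_1,g_2,g_3)\in GL_3^3:\ \det g_1\det g_2\det g_3=1\}}{\{(\lambda_1,\lambda_2,\lambda_3)\in G_m^3:\ \lambda_1\lambda_2\lambda_3=1\}}.
\end{equation}
The center of $\bar H$ is generated by $\epsilon=(\omega,1,1)$, and $V$ is the $\omega$-eigenspace of $\epsilon$. The fixed group of $\epsilon$ in $G^d$ is connected \cite[Theorem 8.1]{Steinberg}, so it equals $H$.

All subsystems of type $A_2$ in $E_6$ are conjugate under the Weyl group. The stabilizer of one of them contains the Weyl group of $A_2\times A_2\times A_2$ with index $2$ (see \cite{Carter}). Hence the normalizer $N$ of $\mathfrak s=\mathfrak{sl}(V_1)$ in $\bar G^d$ contains $\bar H$ with index $2$.

Suppose that a basis $e_0,e_1,e_2$ is chosen in each $V_i$. The diagonal matrices then form a maximal torus of $\bar G^d$. The vectors $e_j\otimes e_j\otimes e_j$ are root vectors. Their roots $\gamma_0,\gamma_1,\gamma_2$ have sum zero and span a subsystem of type $A_2$. Let $S\subset\bar G^d$ be the corresponding subgroup, which is conjugate to the image of $SL(V_1)$. The coroot of $\gamma_2$ is
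\begin{equation}\label{coroot}
\gamma_2^\vee(q)=(q^{-1}d_q,\,d_q,\,d_q),\qquad d_q=\diag(1,1,q),
\end{equation}
and similarly for $\gamma_0$ and $\gamma_1$. The center of $S$ is generated by $\gamma_1^\vee(\omega)\gamma_2^\vee(\omega^2)=(\zeta,\zeta,\zeta)$, where $\zeta=\diag(1,\omega,\omega^2)$. In particular $S\cong SL_3$.

Let $C(a)$ be the matrix with $e_0\mapsto e_1\mapsto e_2\mapsto ae_0$. Then
\[
C(a)^3=\det C(a)=a,\qquad C(aq)=C(a)d_q .
\]
If $a_1a_2a_3=1$, then $(C(a_1),C(a_2),C(a_3))$ is an element of order $3$ of $\bar H$. It permutes the three vectors $e_j\otimes e_j\otimes e_j$ cyclically and normalizes $S$. We put $\rho=(C(1),C(1),C(1))$.

\begin{lemma}\label{cube}
There is a nonempty $\bar H$-stable open subset of $V$ whose points $v$ have the following property. The centralizer $T$ of $v$ in $G^d$ is a maximal torus, and $T\cap H$ is an elementary abelian group of order $27$.
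\end{lemma}

\begin{proof}
We may work over $\bar k$. Consider the set of regular semisimple $v\in V$ whose centralizer in $\mathfrak g$ contains no nonzero vector fixed by $\epsilon$. This set is open and $\bar H$-stable.

The only eigenvalues of $\rho$ on the diagonal Cartan subalgebra are $\omega$ and $\omega^2$. A root vanishing on one of the two eigenspaces would be an eigenvector of $\rho$ with eigenvalue $\omega^{\pm1}$, which is impossible. So both eigenspaces contain regular elements. Now $\rho$ is conjugate to the generator $(\zeta,\zeta,\zeta)$ of the center of $S$, and hence to $\epsilon$ or $\epsilon^{-1}$. Therefore our set is nonempty.

For $v$ in this set, $\epsilon$ normalizes $T$ and satisfies $1+\epsilon+\epsilon^2=0$ in $\End(T)$. The group $T\cap H$ is the kernel of $1-\epsilon$. Its order is $(1-\omega)^3(1-\omega^2)^3=27$, and it is killed by $(2+\epsilon)(1-\epsilon)=3$.
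\end{proof}

Let $O\subset\mathfrak g$ be the orbit of a root vector. It has dimension $22$.

\begin{lemma}\label{three}
There is a $\bar G^d$-stable open subset $U\subset O^3$ such that every triple in $U$ generates a conjugate of $\mathfrak s$, and such that $(n,\rho n,\rho^2n)\in U$ for some $n\in O$.
\end{lemma}

\begin{proof}
Let $U_0$ be the variety of triples of nilpotent matrices of rank one which generate $\mathfrak s$. It is a nonempty open subset of an irreducible variety of dimension $12$. The morphism $\bar G^d\times^NU_0\to O^3$ is injective, because a triple determines the subalgebra that it generates. Its source is irreducible of dimension $78-24+12=66$, and its target is smooth and irreducible of dimension $66$. By Zariski's Main Theorem it is an open immersion. Let $U$ be its image. For $n=e_0\otimes e_0\otimes e_0$, the root vectors $n,\rho n,\rho^2n$ generate the Lie algebra of $S$, so they form a point of $U$.
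\end{proof}

\section{Galois Cohomology and Zero Cycles}

Let $k$ be a perfect field. For a prime $p$, let $k^{(p)}$ be the fixed field of a Sylow $p$-subgroup of $\Gal(\bar k/k)$. A $k$-variety has a zero cycle of degree one if and only if it has a point over $k^{(p)}$ for every $p$. The prime that matters for us is $3$, and we will mostly work under the following hypothesis.

\medskip
\begin{description}
\item[(H)] The field $k$ has characteristic zero, $\Gal(\bar k/k)$ is a pro-$3$ group and $\cd(k)\leq2$.
\end{description}
\medskip

This hypothesis passes to finite extensions. It implies that $k$ has no quadratic extension, that $\omega\in k$, and that every cubic extension of $k$ has the form $k(\sqrt[3]{z})$. We will use four known results.

\begin{description}
\item[(A)] Under (H), the reduced norm of every central simple $k$-algebra is surjective. This is due to Merkurjev and Suslin \cite[Theorem 24.8]{Suslin}.

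\item[(B)] Under (H), a system of $r$ linear or quadratic forms in more than $r$ variables has a nontrivial zero in $k$ \cite[Chapter 4]{Pfister}. Indeed, by B\'ezout's theorem its projective zero locus carries a zero cycle whose degree is a power of $2$.

\item[(C)] Let $k$ be perfect with $\cd(k)\leq2$. If $G$ is simply connected of type $E_6$ with Tits algebra of index at most $3$, then $H^1(k,G)=1$. See \cite{Gille01}, \cite{Chernousov}, \cite{GilleSurvey}.

\item[(D)] Let $k$ have characteristic zero and let $M$ be a connected reductive $k$-group. Let $\mathcal T$ be an $M$-torsor over a nonempty open subset of $\mathbb A^1_k$. Suppose that at each missing closed point, the class of $\mathcal T$ over the completion of $k(t)$ comes from the completed local ring. Then the fibers of $\mathcal T$ at $k$-points are all isomorphic. Indeed, $\mathcal T$ extends to $\mathbb A^1_k$ by gluing \cite[Lemma 4.1.3]{Harder67}, and an $M$-torsor over $\mathbb A^1_k$ is constant by the theorem of Raghunathan and Ramanathan \cite{RR}.
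\end{description}

Assume (H) for the rest of this section. We write $\Br(k)$ additively, and use the same letter for an algebra of degree $3$ and for its class. The symbol $(a,b)$ of degree $3$ is bimultiplicative and alternating. A class is split by $k(\sqrt[3]{z})$ if and only if it has the form $(z,c)$.

For $z\in k^*$, define $\chi_z:\Gal(\bar k/k)\to\mathbb Z/3$ by $\sigma(\sqrt[3]{z})=\omega^{\chi_z(\sigma)}\sqrt[3]{z}$. If $s$ is a rational point of an algebraic group and $s^3=1$, we write $z\cup s$ for the cocycle $\sigma\mapsto s^{\chi_z(\sigma)}$. The element $s$ remains rational in the group twisted by this cocycle. Twisting by $z\cup s$ and then by $z'\cup s$ is the same as twisting by $zz'\cup s$. Let $D$ be an algebra of degree $3$ and let $x\in D$ satisfy $x^3=a\in k^*$. The twist of $D$ by the cocycle $z\cup x$ in $PGL_1(D)$ has class
\begin{equation}\label{twist}
D+(z,a).
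\end{equation}
This formula fixes our sign convention for symbols.

The \emph{Tits class} $t(\xi)\in\Br(k)$ of $\xi\in H^1(k,\bar G^d)$ is the image of $\xi$ in $H^2(k,Z)$. Up to sign, it is the class of the Tits algebra of the twisted group ${}_\xi G^d$. The classes with the same Tits class as $\xi$ are those which come from $H^1(k,{}_\xi G^d)$.

A \emph{triple} is a sequence $(D_1,D_2,D_3)$ of algebras of degree $3$ with $D_1+D_2+D_3=0$. For a triple we have $D_1-D_2=D_2-D_3=D_3-D_1$.

\begin{lemma}\label{triples}
The map $\bar H\to PGL_3^3$ induces a bijection from $H^1(k,\bar H)$ to the set of triples. Let $\xi=\xi(D_1,D_2,D_3)$ denote the image of a triple in $H^1(k,\bar G^d)$. Then $t(\xi)=D_1-D_2$, and the map $H^1(k,Z)\to H^1(k,{}_\xi G^d)$ is trivial.
\end{lemma}

\begin{proof}
The obstruction to lifting a class from $PGL_3^3$ to $\bar H$ is the sum of the three algebras. So the image of $H^1(k,\bar H)$ is the set of triples. Since $\nu\cong\mu_3^2$ by two of its coordinates, the triple determines the image of a class in $H^2(k,\nu)$. The corresponding fiber of $H^1(k,\bar H)\to H^2(k,\nu)$ is a quotient of $H^1(k,\prod SL_1(D_i))$, which is trivial by (A).

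The formula for $t(\xi)$ follows from our identification of $Z$. Finally, $\nu\to Z$ has a section, so $Z\to{}_\xi G^d$ factors through $\prod SL_1(D_i)$.
\end{proof}

By \eqref{Hbar} and Hilbert's Theorem 90, a rational point $s$ of the form of $\bar H$ attached to a triple is represented by elements $x_i\in D_i^*$ with $\prod\Nrd(x_i)=1$. We have $s^3=1$ exactly when the $x_i^3$ are scalars $a_i$ with $a_1a_2a_3=1$. In that case, \eqref{twist} shows that twisting $\xi(D_1,D_2,D_3)$ by $z\cup s$ gives
\begin{equation}\label{twisttriple}
\xi\bigl(D_1+(z,a_1),\ D_2+(z,a_2),\ D_3+(z,a_3)\bigr).
\end{equation}

\begin{lemma}\label{adapted}
Let $P$ be a $\bar G^d$-torsor over $k$ with class $\xi$, and let $\bar G$ be the twist of $\bar G^d$ by $P$.
\begin{enumerate}
\item If $t(\xi)$ has index at most $3$ over a cubic extension $K$, then $\xi=\xi(D_1,D_2,D_3)$ for a triple in which $D_1$ is split by $K$.
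\item Suppose that $t(\xi)=-D$ with $D$ of degree $3$. Let $s\in\bar G(k)$ be conjugate to $\rho$ over $\bar k$. Then $P$ has a reduction to $\bar H$ with triple $(0,D,-D)$ such that $s$ lies in the corresponding form of $\bar H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak g'$, $O'$ and $U'$ be the twists of $\mathfrak g$, $O$ and $U$ by $P$. A subalgebra $\mathfrak s'\subset\mathfrak g'$ which is conjugate to $\mathfrak s$ over $\bar k$ defines a reduction of $P$ to $N$. Since $k$ has no quadratic extension, this refines to a reduction to $\bar H$. If $(D_1,D_2,D_3)$ is its triple, then $\mathfrak s'=\mathfrak{sl}_1(D_1)$.

(1) By (C), the class $\xi_K$ is determined by its Tits class. So it equals $\xi(0,B,-B)$ for some $B$ over $K$, and $O'(K)$ is nonempty. Reductive groups are unirational, so the $k$-points of $R_{K/k}(O'_K)$ are Zariski dense. Let $\sigma$ generate $\Gal(K/k)$. By Lemma \ref{three} there is $n\in O'(K)$ with $(n,\sigma n,\sigma^2n)\in U'$. The subalgebra generated by these three elements is stable under $\sigma$, so it descends to a subalgebra $\mathfrak s'$ as above. Since $\mathfrak s'\otimes K$ contains the nonzero nilpotent element $n$, the field $K$ splits $D_1$.

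(2) In the same way, $O'(k)$ is dense in $O'$. By Lemma \ref{three}, the condition $(n,sn,s^2n)\in U'$ defines a nonempty open subset of $O'$. Choose a rational point $n$ in it, and let $\mathfrak s'$ be generated by $n,sn,s^2n$. Then $D_1=0$, and the Tits class shows that the triple is $(0,D,-D)$. The element $s$ normalizes $\mathfrak s'$. As it has order $3$, it lies in the form of $\bar H$, which has index $2$ in the normalizer.
\end{proof}

\begin{lemma}\label{flex}
Let $(D_1,D_2,D_3)$ be a triple such that $D_1-D_2$ has index $9$. Then there are $z_i,a_i\in k^*$ with $D_i=(z_i,a_i)$ and $a_1a_2a_3=1$.
\end{lemma}

\begin{proof}
All three differences $D_i-D_{i+1}$ have index $9$. So each $D_i$ is a division algebra, and no two of them have a common cubic subfield.

Twist $V$, $H$ and $G^d$ by the $\bar H$-torsor of the triple. The twist of $V$ is a $k$-vector space, so it has a rational point $v$ in the open set of Lemma \ref{cube}. The pro-$3$ group $\Gal(\bar k/k)$ acts on the resulting group $(T\cap H)/Z\cong(\mathbb Z/3)^2$. It therefore fixes an element $s\neq1$. Since $s$ fixes $v$, it is not a power of $\epsilon$.

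Write $s=(x_1,x_2,x_3)$, with $x_i^3=a_i$ and $a_1a_2a_3=1$. The $x_i$ are not all scalars. Since $D_i$ is a division algebra and $\omega\in k$, the element $x_i$ is a scalar if and only if $a_i$ is a cube. If one $a_i$ were a cube, the other two would define a common cubic subfield of two of the algebras. Hence each $k(x_i)=k(\sqrt[3]{a_i})$ is a maximal subfield of $D_i$, and the lemma follows.
\end{proof}

\section{Algebras of Degree Three}

In this section we show that certain distinct triples have the same image in $H^1(k,\bar G^d)$. We assume (H) throughout. The first lemma supplies the base changes that we need.

Let $L=k(\theta)$ be a cubic extension and let $B$ be a central division $L$-algebra of degree $3$. We say that two nonzero elements $h,h'\in k+k\theta$ are \emph{linked} if there is a polynomial $b(t)\in B[t]$ with the following properties.
\begin{itemize}
\item $\Nrd(b(t))=u(t)-\theta v(t)$ for some $u,v\in k[t]$.
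\item For every field $F\supset L$ and every $\tau\in F$, the element $b(\tau)\in B\otimes_LF$ is nonzero.
\item $\Nrd(b(t_0))\in k^*h$ and $\Nrd(b(t_1))\in k^*h'$ for some $t_0,t_1\in k$.
\end{itemize}

\begin{lemma}\label{conic}
Suppose that $B$ has a maximal subfield $K\otimes_kL$, where $K$ is a cubic extension of $k$. Then any two nonzero elements $h,h'$ of $k+k\theta$ are linked to a common element.
\end{lemma}

\begin{proof}
Let $\ell:L\to k$ be a linear form with kernel $k+k\theta$. Then $\Phi=\ell\circ\Nrd$ is a cubic form on the $k$-vector space $B$, and
\begin{equation}\label{cone}
\Phi(x\lambda)=N_{K/k}(\lambda)\Phi(x)\qquad\text{for }x\in B,\ \lambda\in K.
\end{equation}
By (A), choose $x,y\in B$ with reduced norms $h,h'$. We may multiply $y$ by any element of reduced norm $1$. These elements do not all lie in $K\otimes L$, so we may assume that $y\notin x(K\otimes L)$.

Let $d\Phi_x$ be the differential of $\Phi$ at $x$. The linear form $\lambda\mapsto d\Phi_x(y\lambda)$ on $K$ vanishes at some $\lambda\neq0$. Replace $y$ by $y\lambda$. Then $d\Phi_x(y)=0$, while we still have $\Nrd(y)\in k^*h'$ and $y\notin x(K\otimes L)$.

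Choose $\kappa\in K\setminus k$. The elements $x,x\kappa,y$ are linearly independent over $L$. By \eqref{cone}, $\Phi$ vanishes on $xK$. So
\[
\Phi(\alpha x+\beta x\kappa+\gamma y)=\gamma\, Q(\alpha,\beta,\gamma)
\]
for a quadratic form $Q$ over $k$. We have $Q(1,0,0)=d\Phi_x(y)=0$ and $Q(0,0,1)=\Phi(y)=0$. Two distinct rational points of the locus $Q=0$ in $\mathbb P^2$ are joined inside it by a smooth conic, by a line, or by two lines defined over $k$. Parametrize each such curve by three polynomials $\alpha,\beta,\gamma\in k[t]$ without common zero, in such a way that the points to be joined have finite parameters. Put
\[
b(t)=\alpha(t)x+\beta(t)x\kappa+\gamma(t)y .
\]
Then $\Phi(b(t))=0$, which is the first property. The second property follows from linear independence over $L$. In the case of two lines, the reduced norm at their common point is nonzero because $B$ is a division algebra. This proves the lemma.
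\end{proof}

Let $D$ be a central division $k$-algebra of degree $3$. A nonzero element $y\in D$ is a \emph{Kummer element} if $\Trd(y)=\Trd(y^2)=0$. Equivalently, $y$ is not a scalar and $y^3$ is a scalar. In that case $y^3=\Nrd(y)$, and we call this scalar a \emph{slot} of $D$. The algebras $D$ and $D^{op}$ have the same Kummer elements and the same slots.

Fix $z\in k^*$. If $a$ and $b$ are slots of $D$, then $D+(z,a)$ and $-D+(z,b)$ have index at most $3$. So we may define
\[
[a,b]=\xi\bigl((z,a^{-1}b^{-1}),\ D+(z,a),\ -D+(z,b)\bigr).
\]
Its Tits class is $(z,a/b)-D$. For $g\in D^*$, let $W_g$ be the set of $y\in D$ such that both $y$ and $gy$ are Kummer elements.

\begin{lemma}\label{line}
Let $g\in D^*$ and let $y,y'\in W_g$. Suppose that every nonzero element of $ky+ky'$ lies in $W_g$. Then
\[
[\Nrd(gy),\Nrd(y)]=[\Nrd(gy'),\Nrd(y')].
\]
\end{lemma}

\begin{proof}
We may assume that $z$ is not a cube and that $y,y'$ are linearly independent, since otherwise the two triples coincide. Put $K=k(\sqrt[3]{z})$ and $w=\Nrd(g)$. The cubic polynomial $c(T)=\Nrd(Ty+y')$ has no root in $k$. Let $L=k(\theta)$ be the cubic field generated by a root.

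\smallskip
\emph{Step 1: a family of torsors.}
Let $\bar H_0\subset\bar G_0$ be the forms of $\bar H\subset\bar G^d$ attached to the triple $(M_3(k),D,D^{op})$. Given coprime polynomials $u,v\in k[t]$, put
\[
Y=uy+vy',\qquad q=\Nrd(Y),\qquad s=\bigl(q^{-1}C(q/w),\ gY,\ Y\bigr).
\]
The trace conditions defining $W_g$ hold identically on $ky+ky'$. So the cubes of the three components of $s$ equal their reduced norms, which are $q^{-2}w^{-1}$, $wq$ and $q$. Thus $s\in\bar H_0(k[t,1/q])$ and $s^3=1$. The cocycle $z\cup s$ defines a $\bar G_0$-torsor $\mathcal T$ over $\Spec k[t,1/q]$.

The polynomial $q$ has no zero in $k$. Identify $H^1(k,\bar G_0)$ with $H^1(k,\bar G^d)$ by twisting. By \eqref{twisttriple}, the fiber of $\mathcal T$ at $t_0\in k$ is $[wq(t_0),q(t_0)]$. It depends only on the point $(u(t_0):v(t_0))$ of $\mathbb P^1(k)$. The two classes to be compared correspond to $(1:0)$ and $(0:1)$.

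\smallskip
\emph{Step 2: an algebra over $L$.}
The elements $n_3=\theta y+y'$ and $n_2=gn_3$ of $D\otimes L$ are nonzero and have cube zero. So $L$ splits $D$. By Lemma \ref{triples} we may identify $\bar H_0\subset\bar G_0$ with $\bar H\subset\bar G^d$ over $L$. Thus
\[
M_3(L)=\End(V_1),\qquad D\otimes L=\End(V_2),\qquad D^{op}\otimes L=\End(V_3).
\]
Since $\theta$ is a simple root of $c$, the nilpotent matrices $n_2$ and $n_3$ have rank $2$. For $i=2,3$, choose a basis of $V_i$ of the form $f_i,\ n_if_i,\ n_i^2f_i$. In $V_1$ use the standard basis. These bases define a subgroup $S\subset\bar G^d_L$ as in Section 1. It is normalized by
\[
s_0=\bigl(C(1/w),\ C(w),\ C(1)\bigr)\in\bar H(L).
\]
The twist of $S$ by $z\cup s_0$ is an inner form of $SL_3$, because $s_0$ has odd order. Write it as $SL_1(B)$, with $B$ of degree $3$ over $L$. The algebra $B$ is split by $L(\sqrt[3]{z})$, and it does not depend on $u$ and $v$.

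\smallskip
\emph{Step 3: the ramification.}
Consider a closed point of $\mathbb A^1_k$ at which $q$ vanishes. Let $F$ be its residue field, let $\tau\in F$ be the image of $t$, and let $F[[\pi]]$ be the completed local ring. We have $v(\tau)\neq0$, and $u(\tau)/v(\tau)$ is a root of $c$. We embed $L$ in $F$ by sending $\theta$ to this root. We claim that if $F$ splits $B$, then the class of $\mathcal T$ over $F((\pi))$ comes from $F[[\pi]]$.

We have $Y(\tau)=v(\tau)n_3$. Let $h_3$ be the endomorphism of $V_3\otimes_LF[[\pi]]$ which sends $n_3^jf_3$ to $Y^jf_3$ for $j=0,1,2$. Its determinant is congruent to $v(\tau)^3$ modulo $\pi$, so it is the cube of a unit. After scaling $h_3$ we may assume that $\det h_3=1$. By construction $h_3^{-1}Yh_3=C(q)$. In the same way we find $h_2$ of determinant $1$ with $h_2^{-1}gYh_2=C(wq)$. By \eqref{coroot}, the element $(1,h_2,h_3)$ of $\bar H$ conjugates $s$ to
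\[
s_1=\bigl(q^{-1}C(q/w),\ C(wq),\ C(q)\bigr)=s_0\,\gamma_2^\vee(q).
\]
Since $\gamma_2^\vee(q)\in S$ and $s_0$ normalizes $S$, we have $s_1^js_0^{-j}\in S$ for all $j$. So $z\cup s_1$ is the product of a cocycle with values in the twisted group $SL_1(B)$ and the cocycle $z\cup s_0$. If $F$ splits $B$, then $H^1(F((\pi)),SL_1(B))=1$. In that case $z\cup s$ is cohomologous to $z\cup s_0$ in $\bar G^d$ over $F((\pi))$. The latter cocycle is defined over $F$, which proves the claim.

\smallskip
\emph{Step 4: the choice of $u$ and $v$.}
If $B$ is split, take $(u,v)=(1-t,t)$. The lemma then follows from Step 3 and (D).

Otherwise $B$ is a division algebra with maximal subfield $K\otimes L$. Identify $\mathbb P^1(k)$ with the set of lines in $k+k\theta$, by sending $(u:v)$ to $k(u-\theta v)$. By Lemma \ref{conic}, it is enough to show that two linked elements give the same class. Let $b(t)$ link them, and write
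\[
\Nrd(b(t))=d(t)\bigl(u(t)-\theta v(t)\bigr)
\]
with $d,u,v\in k[t]$ and $u,v$ coprime. Form the torsor $\mathcal T$ with this pair $u,v$. At a zero of $q$, in the notation of Step 3, we have $u(\tau)=\theta v(\tau)$. So $b(\tau)$ is a nonzero element of $B\otimes_LF$ with reduced norm zero. Hence $F$ splits $B$. By Step 3 and (D), all rational fibers of $\mathcal T$ are isomorphic. The classes attached to the two linked elements are among these fibers.
\end{proof}

\begin{lemma}\label{ratio}
Every element of $k^*$ is a quotient $a/b$ of two slots of $D$. For fixed $D$ and $z$, the class $[a,b]$ depends only on the Brauer class $(z,a/b)$.
\end{lemma}

\begin{proof}
For $g\in D^*$, the set $W_g$ consists of the nontrivial zeros of two linear and two quadratic forms in nine variables. It is nonempty by (B). Together with (A), this proves the first assertion.

Let $y,y'\in W_g$. By (B) there is $y''\in W_g$ which satisfies the four additional linear equations
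\[
\Trd(yy'')=\Trd(gy\,gy'')=\Trd(y'y'')=\Trd(gy'\,gy'')=0,
\]
because there are eight equations in all. Then Lemma \ref{line} applies to the pair $y,y''$ and to the pair $y',y''$. So the class $[\Nrd(gy),\Nrd(y)]$ does not depend on $y\in W_g$. Denote it by $[g]$.

If $a$ and $b$ are the cubes of Kummer elements $x$ and $y$, then $[a,b]=[xy^{-1}]$ and $\Nrd(xy^{-1})=a/b$. It remains to show that $[g]=[g']$ whenever $(z,\Nrd g)=(z,\Nrd g')$. By (B) there is $y\in W_g\cap W_{g'}$, since this set is defined by six equations. If we compute $[g]$ and $[g']$ using this $y$, the two triples are equal.
\end{proof}

For $w\in k^*$, we write $\eta(D,z,w)$ for the class $[a,b]$, where $a,b$ are any slots of $D$ with $(z,a/b)=(z,w)$. Its Tits class is $(z,w)-D$.

\section{Main Result}

In the next three lemmas we assume (H) and fix a class $A\in\Br(k)$ of index $9$. Call $w\in k^*$ \emph{admissible} if $A=(z,w)-D$ for some $z\in k^*$ and some algebra $D$ of degree $3$. Such a $D$ is necessarily a division algebra.

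\begin{lemma}\label{onlyw}
If $A=(z,w)-D=(z',w)-D'$, then $\eta(D,z,w)=\eta(D',z',w)$.
\end{lemma}

\begin{proof}
Choose Kummer elements $x,y\in D$ whose cubes $a,b$ satisfy $a/b=w$. Then $s=(C(a^{-1}b^{-1}),x,y)$ is a rational point of order $3$ of the form of $\bar H$ attached to $(0,D,-D)$. Over $\bar k$ it is conjugate to $\rho$. For $f\in k^*$, let $P_f$ be the $\bar G^d$-torsor obtained from $\xi(0,D,-D)$ by twisting with $f\cup s$. By \eqref{twisttriple}, its class is $\eta(D,f,w)$.

The Tits class of $P_{z/z'}$ is $(z/z',w)-D=-D'$. The element $s$ is a rational point of the twist of $\bar G^d$ by $P_{z/z'}$, and $P_z$ is obtained from $P_{z/z'}$ by twisting with $z'\cup s$. By Lemma \ref{adapted}(2), the torsor $P_{z/z'}$ has a reduction with triple $(0,D',-D')$ in which $s=(x_1,x_2,x_3)$. Put $a_i=x_i^3$, so that $a_1a_2a_3=1$. By \eqref{twisttriple},
\[
\eta(D,z,w)=\xi\bigl((z',a_1),\ D'+(z',a_2),\ -D'+(z',a_3)\bigr).
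\]
Comparing Tits classes gives $A=(z',a_2/a_3)-D'$, so $(z',a_2/a_3)=(z',w)$. Each of $a_2,a_3$ is either a cube or a slot of $D'$. If one of them were a cube, then $A$ would have index at most $3$. So both are slots, and the right hand side above is $\eta(D',z',w)$.
\end{proof}

We may therefore write $\eta_w$ for the class attached to an admissible element $w$. It depends only on $w$ modulo cubes.

\begin{lemma}\label{symplectic}
Suppose that $A=(b_1,b_2)+(b_3,b_4)$. For $0\neq m\in(\mathbb Z/3)^4$, the element $b^m=\prod b_i^{m_i}$ is admissible, and $\eta_{b^m}$ does not depend on $m$.
\end{lemma}

\begin{proof}
Give $(\mathbb Z/3)^4$ its standard symplectic form $\langle\ ,\ \rangle$. Since the symbol is bimultiplicative and alternating, every symplectic basis $m,n,m',n'$ gives
\[
A=(b^m,b^n)+(b^{m'},b^{n'}).
\]
Every nonzero vector is the second member of some symplectic basis, so every $b^m$ with $m\neq0$ is admissible.

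Suppose that $\langle m,n\rangle=1$. Complete $m,n$ to a symplectic basis and put $D=-(b^{m'},b^{n'})$. Then
\[
A+D=(b^m,b^n)=(b^m,b^{m+n})=(b^{-n},b^{m+n})=(b^{-n},b^m).
\]
Lemmas \ref{ratio} and \ref{onlyw} give
\[
\eta_{b^n}=\eta(D,b^m,b^{m+n})=\eta(D,b^{-n},b^{m+n})=\eta_{b^m}.
\]
Exchanging $m$ and $n$ if necessary, we see that $\eta_{b^m}=\eta_{b^n}$ whenever $\langle m,n\rangle\neq0$. Finally, for any two nonzero vectors there is a third which is orthogonal to neither.
\end{proof}

\begin{lemma}\label{standard}
Let $(D_1,D_2,D_3)$ be a triple with $D_1-D_2=A$, and suppose that $D_1=(z,c)$. Then $\xi(D_1,D_2,D_3)=\eta_z$.
\end{lemma}

\begin{proof}
By Lemma \ref{flex}, write $D_i=(z_i,a_i)$ with $a_1a_2a_3=1$. Put $D=(z_2/z_1,a_2)$. Then
\[
D_1=(z_1,a_2^{-1}a_3^{-1}),\qquad D_2=D+(z_1,a_2),\qquad D_3=-D+(z_1,a_3).
\]
Hence $A=(z_1,a_2/a_3)-D$, and $D$ is a division algebra. The third equation gives $D=(z_1/z_3,a_3)$, so both $a_2$ and $a_3$ are slots of $D$. Since $a_2/a_3$ and $a_1/a_2$ agree modulo cubes, we get
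\[
\xi(D_1,D_2,D_3)=\eta(D,z_1,a_2/a_3)=\eta_{a_1/a_2}.
\]
Lemma \ref{symplectic} applied to $A=(z_1,a_1)+(a_2,z_2)$ gives $\eta_{a_1/a_2}=\eta_{a_2}$. Applied to $A=(z,c)+(a_2,z_2)$, it shows that $z$ is admissible and that $\eta_{a_2}=\eta_z$.
\end{proof}

We can now prove Conjecture II for our groups over fields with pro-$3$ Galois group.

\begin{theorem}\label{pro3}
Let $k$ be a perfect field of cohomological dimension $\leq 2$ whose absolute Galois group is a pro-$3$ group. Let $G$ be a simply connected $k$-group of type $E_6$ whose Tits algebra has index at most $9$. Then $H^1(k,G)=1$.
\end{theorem}

\begin{proof}
By (C) we may assume that the index is $9$.

Suppose first that $k$ has characteristic zero, so that (H) holds. Since $k$ has no quadratic extension, $G={}_\xi G^d$ for some $\xi\in H^1(k,\bar G^d)$. Put $A=t(\xi)$. A maximal subfield of the division algebra of class $A$ has degree $9$. As the Galois group is pro-$3$, it contains a cubic extension $K=k(\sqrt[3]{z})$. Then $A_K$ has index $3$.

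Let $\xi'$ be any class with $t(\xi')=A$. By Lemma \ref{adapted}(1), $\xi'=\xi(D_1,D_2,D_3)$ for a triple with $D_1=(z,c)$. By Lemma \ref{standard}, $\xi'=\eta_z$. So there is only one class with Tits class $A$, and it comes from a triple. The uniqueness shows that $H^1(k,G)\to H^1(k,G/Z)$ is trivial, so $H^1(k,Z)\to H^1(k,G)$ is surjective. By Lemma \ref{triples} the latter map is also trivial. Hence $H^1(k,G)=1$.

Now suppose that $k$ has characteristic $p>0$. Then $p\neq3$, because the Brauer group of a perfect field of characteristic $3$ has no $3$-torsion. Let $X$ be a $G$-torsor, and let $E$ be the fraction field of the ring of Witt vectors $W(k)$. By Hensel's lemma, $G$ and $X$ lift to a semisimple group scheme and a torsor $\mathcal X$ over $W(k)$ \cite[XXIV, 1.21 and 8.1]{SGA3}. The Tits algebra of the generic fiber has index at most $9$.

Adjoin to $E$ a compatible system of $3^n$-th roots of $p$. The resulting field has residue field $k$, and its inertia group has order prime to $3$. Let $E'$ be the fixed field of a Sylow $3$-subgroup of its absolute Galois group. This Sylow subgroup maps isomorphically onto $\Gal(\bar k/k)$. So $E'$ has residue field $k$ and satisfies (H). By the first case, $\mathcal X$ has a point over a finite extension $E''$ of $E$ contained in $E'$. A generically trivial torsor under a semisimple group scheme over a complete discrete valuation ring is trivial \cite{Nisnevich}. So $\mathcal X$ has a point over the valuation ring of $E''$, and $X(k)\neq\emptyset$.
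\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
For $p\neq3$, the Tits algebra of $G$ splits over $k^{(p)}$, so $X(k^{(p)})\neq\emptyset$ by (C). If the Tits algebra is not a division algebra, then its index divides $9$, and $X(k^{(3)})\neq\emptyset$ by Theorem \ref{pro3}. Hence $X$ has a zero cycle of degree one.

If the index over $k^{(3)}$ is $27$, then it drops to $9$ over a cubic extension of $k^{(3)}$ contained in a maximal subfield. By Theorem \ref{pro3}, $X$ has a point over this extension. So $X$ has a closed point of degree not divisible by $9$, and therefore a zero cycle of degree three.
\end{proof}

\begin{proof}[Proof of Corollary \ref{introcor}]
In positive characteristic we have $\cd(k)\leq2$ and Theorem \ref{intro} applies. So assume that $k$ has characteristic zero, and let $X$ be a principal homogeneous space under $G$. If $X$ has a zero cycle of degree one, then it has a closed point of odd degree. Its residue field embeds in every real closure of $k$.

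Conversely, suppose that $X$ has a point over every real closure. For odd $p$, the field $k^{(p)}$ contains $\sqrt{-1}$ and so has cohomological dimension $\leq2$. Thus $X(k^{(p)})\neq\emptyset$ by (C) and Theorem \ref{pro3}. Let $F=k^{(2)}$. The Tits class of $G_F$ is trivial, so $G_F$ is the twist of $G^d$ by a $G^d$-torsor. The real closures $F_v$ of $F$ are real closures of $k$. It is therefore enough to show that
\[
H^1(F,G^d)\to\prod_vH^1(F_v,G^d)
\]
is injective.

The set $H^1(F,G^d)$ classifies the cubic forms $\lambda N_J$, where $\lambda\in F^*$ and $N_J$ is the norm of an Albert algebra $J$ \cite[\S3]{Garibaldi}. Since $F$ has no cubic extension, $\lambda$ is a cube and $J$ is reduced. The norms of two reduced Albert algebras are similar if and only if their coordinate octonion algebras are isomorphic \cite[Chapter 5]{SV}. So the classes over $F$, and likewise over each $F_v$, correspond to octonion algebras. The required injectivity is then the Hasse principle in type $G_2$ \cite{BP98}.

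The last assertion of the corollary follows, since twisting by a $G$-torsor does not change the Tits algebra.
\end{proof}

For a $k$-variety $X$, let $N_q(X/k)$ be the subgroup of the Milnor group $K_q^M(k)$ generated by the norms from the finite extensions over which $X$ has a point. Izquierdo and Lucchini Arteche \cite{ILA} conjecture that $N_q(X/k)=K^M_q(k)$ whenever $\cd(k)\leq q+2$ and $X$ is a torsor under a simply connected semisimple group.

\begin{corollary}\label{higher}
Let $q\geq0$ and let $k$ be a field of characteristic zero with $\cd(k)\leq q+2$. Let $G$ be a simply connected $k$-group of type $E_6$ whose Tits algebra is not a division algebra. Then $N_q(X/k)=K^M_q(k)$ for every principal homogeneous space $X$ under $G$.
\end{corollary}

\begin{proof}
By the transfer principle for norm groups \cite[Theorem C]{ILA}, it suffices to find a model of $X$ over a countable subfield $k_0\subset k$ which has a zero cycle of degree one over every extension of $k_0$ of cohomological dimension $\leq2$. Choose $k_0$ so that $G$ and $X$ are defined over it and the Tits algebra already has a zero divisor over it. Theorem \ref{intro} then applies over each such extension.
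\end{proof}

\end{document}
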